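\documentclass[a4paper]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\CA}{\mathcal{A}}\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}\newcommand{\CI}{\mathcal{I}}
\newcommand{\CN}{\mathcal{N}}\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}\newcommand{\CT}{\mathcal{T}}
\newcommand{\oC}{\overline{\mathcal{C}}}
\newcommand{\fb}{\mathfrak{b}}\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fh}{\mathfrak{h}}\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\M}{\mathrm{M}}
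\newcommand{\N}{\mathrm{N}}\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Trd}{\mathrm{Trd}}\newcommand{\End}{\mathrm{End}}
\newcommand{\LJ}{\mathrm{LJ}}\newcommand{\Br}{\mathrm{Br}}
\newcommand{\op}{\mathrm{op}}\newcommand{\inv}{\mathrm{inv}}
\newcommand{\vol}{\mathrm{vol}}\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\wh}{\widehat}\newcommand{\lr}{\leftrightarrow}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Guo--Jacquet transfer in every characteristic\\ and the Bernstein center}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that smooth transfer for the Guo--Jacquet relative trace formulae commutes with the Bernstein center. We deduce that the transfer exists, in both directions, for every inner form of $\GL_{2n}$ over every non-archimedean local field, including those of characteristic $2$.
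\end{abstract}

\section{Introduction}

\paragraph{History}
Guo and Jacquet \cite{guo} conjectured a higher rank version of Waldspurger's theorem on toric periods. It relates the periods over $\GL_n\times\GL_n$ of cusp forms on $\GL_{2n}$ to periods, on an inner form, over the centralizer of a quadratic extension. They proposed to prove it by comparing two relative trace formulae. Guo proved the fundamental lemma for the unit element, and a simple form of the comparison was carried out in \cite{fmw}.

C.~Zhang \cite[Theorem 1.2]{zh1} obtained the smooth transfer over $p$-adic fields when the inner form is $\GL_n$ of a quaternion algebra, building on \cite{wa} and \cite{wz}. Split quadratic algebras were treated in \cite{zh2} and general central simple algebras in \cite{xue1}; a twisted variant is in \cite{xz}. These theorems assume characteristic $0$. They also give no spectral information: they do not say, for example, in which Bernstein components a transfer can be found. For endoscopy, compatibility with the Bernstein center was formulated as a conjecture by Haines \cite{hai}; for ordinary orbital integrals on inner forms of $\GL_n$, see \cite{co}.

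\paragraph{Results of this article}
Let $F$ be a non-archimedean local field of any characteristic. Let $E$ be a quadratic \'etale $F$-algebra, possibly split, and $\eta$ the associated character of $F^\times$. Let $A$ be a central simple $F$-algebra of degree $2n$ which contains $E$ and is free over it. Put
$$G=\GL_{2n}(F),\quad H=\GL_n(F)\times\GL_n(F),\quad G'=A^\times,\quad H'=Z_{G'}(E),$$
and write $\eta(h)=\eta(\det h)$. We write $\CC$ for $C_c^\infty$.

The regular semisimple double cosets in $G$ and in $G'$ are classified by a polynomial $P_g$ of degree $n$ (see \S\ref{orbits}), and the stabilizer of $g$ is $L^\times$, where $L=F[T]/(P_g)$. Every regular polynomial occurs in $G$. Those which occur in $G'$ are said to \emph{come from $G'$}. Fix Haar measures on $H$ and $H'$, and give $\CO_L^\times$ volume $1$. For $f\in\CC(G)$ and regular $g=\mat abcd$, put $\kappa(g)=\eta(\det cd)$ and
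$$O(P_g,f)=\kappa(g)\int_{L^\times\backslash H\times H}f(h_1^{-1}gh_2)\,\eta(h_2)\,dh_1\,dh_2 .$$
For $f'\in\CC(G')$ define $O(P,f')$ in the same way without $\kappa$ and $\eta$, and set it equal to $0$ if $P$ does not come from $G'$. We call $f$ and $f'$ \emph{transfers} of each other, and write $f\lr f'$, if $O(P,f)=O(P,f')$ for all regular $P$. Let $\CC(G)_0$ be the space of $f$ such that $O(P,f)=0$ whenever $P$ does not come from $G'$. Let $\oC(G)$ be the space of coinvariants of $\CC(G)$ for $(H\times H,1\otimes\eta)$, and $\oC(G')$ that of $\CC(G')$ for $H'\times H'$.

\begin{thm}\label{main1}
Every $f'\in\CC(G')$ has a transfer in $\CC(G)$, and every $f\in\CC(G)_0$ has a transfer in $\CC(G')$. The class of the transfer in $\oC(G)$, respectively in $\oC(G')$, is unique.
\end{thm}

The Jacquet--Langlands correspondence gives a homomorphism $z\mapsto z'$ from the Bernstein center $\fZ(G)$ to $\fZ(G')$, which we recall in \S\ref{notations}.

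\begin{thm}\label{main2}
If $f\lr f'$, then $z*f\lr z'*f'$ for every $z\in\fZ(G)$.
\end{thm}

Together, the two theorems say that transfer is an isomorphism of $\fZ(G)$-modules
$$\CT:\oC(G')\xrightarrow{\ \sim\ }\oC(G)_0,$$
where $\oC(G)_0$ is the image of $\CC(G)_0$. Other conventions for the orbital integrals on $G$ differ from ours by a sign or a twist by $\eta\circ\det$. This is immaterial for Theorem \ref{main1}, but not for Theorem \ref{main2}.

The existence statement is new in positive characteristic. The uniqueness statement is the density of regular orbital integrals; for $(G,H)$ in characteristic $0$, see \cite{xue2}. To our knowledge Theorem \ref{main2} is new in every characteristic. Archimedean fields are not considered here.

A \emph{relative character} of an irreducible representation $\pi$ of $G$ is a linear form on $\oC(G)$ whose value at $f$ depends only on $\pi(f)$. We use the same term for $G'$.

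\begin{cor}\label{maincor}
\begin{enumerate}
\item Let $e\in\fZ(G)$ be the idempotent of a set of Bernstein components. If $f'=e'*f'$, then $f'$ has a transfer $f$ with $f=e*f$. If $f=e*f$ lies in $\CC(G)_0$, it has a transfer $f'$ with $f'=e'*f'$.
\item In the unramified situation of \S\ref{FL}, every spherical Hecke function is a transfer of itself.
\item Let $\pi$ be a supercuspidal representation of $G$, and $\pi'$ the corresponding representation of $G'$. Composition with $\CT$ maps the relative characters of $\pi$ onto those of $\pi'$.
\end{enumerate}
\end{cor}

The second assertion is the fundamental lemma formulated in \cite[(1.12)]{guo}; see also \cite[Conjecture 3.11]{lm}.

As in \cite{wz,zh1}, existence is reduced to the compatibility of transfer with the Fourier transform on the tangent spaces. In \cite{zh1} this compatibility rests on the representability of Fourier transforms of orbital integrals and on limit formulae, which are proved there in characteristic $0$. We need neither. We show that the Fourier transform can be read off from a single element of the Bernstein center, a coefficient of a highly ramified Godement--Jacquet $\gamma$-factor. Theorem \ref{main1} thus follows from Theorem \ref{main2}. Luna slices are replaced by a Morita equivalence, which also works at inseparable points.

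Theorem \ref{main2} is proved with a simple global trace formula, in the tradition of \cite{dkv,hal}. To obtain the required vanishing, we put the same local datum at $2n$ places. Godement--Jacquet transforms were used for a different relative comparison by Mao and Wan \cite{mw}, who pass from Fourier transforms to Hecke operators. Here the implication goes the other way.

\paragraph{Structure of this article}
We fix notation in \S\ref{notations} and study orbits, descent and the null-cone in \S\ref{pairs}. In \S\ref{transfer} we prove a fundamental lemma and reduce Theorem \ref{main1} to Theorem \ref{fourier}, on Fourier transforms. In \S\ref{local} we deduce Theorem \ref{fourier} from Theorem \ref{main2}, which is proved in \S\ref{global}.

\section{Notations and conventions}\label{notations}

\paragraph{Fields}
The symbols $\CO$, $\varpi$, $v$, $q$ denote the ring of integers, a uniformizer, the valuation and the residual cardinality of $F$. Fix an additive character $\psi$ of conductor $\CO$. Fourier transforms on a central simple algebra, or on a nondegenerate subspace of it, are taken with the kernel $\psi(\Trd\,XY)$ and the self-dual measure.

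\paragraph{$\ell$-spaces}
If a unimodular group $H$ with a quadratic character $\eta$ acts on an $\ell$-space $Y$, we write $\oC(Y)$ for the $(H,\eta)$-coinvariants of $\CC(Y)$. A function is \emph{trivial} if its class in $\oC(Y)$ is zero.

We use \emph{Frobenius descent} \cite{be} in the following form. Let $M\subset H$ be closed and unimodular, and let $Y\to H/M$ be continuous and equivariant, with fiber $Y_0$ over the base point. Integration over $M$, and integration over $H$ against $\eta$, map $\CC(H\times Y_0)$ onto $\CC(Y)$ and $\CC(Y_0)$ respectively. These maps induce an isomorphism $\oC(Y)\simeq\oC(Y_0)$, which preserves orbital integrals at points of $Y_0$.

\paragraph{Bernstein centers}
An element $z$ of the Bernstein center is a regular function on the variety of cuspidal supports. It acts on test functions by $\pi(z*f)=z(\pi)\pi(f)$, and this action commutes with translations.

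Let $A$ be central simple of degree $N$. By \cite{dkv,ba1,ba3}, there is a surjection $\LJ$ from the Grothendieck group of $\GL_N(F)$ to that of $A^\times$ which preserves characters on corresponding regular classes, up to a fixed sign. It commutes with twists and parabolic induction. It sends a product $\delta_1\times\dots\times\delta_r$ of essentially square-integrable representations to the product of their Jacquet--Langlands transfers, or to $0$ if the Levi subgroup does not transfer. In the first case the cuspidal supports of the two products determine each other. This gives an injective morphism from the variety of cuspidal supports of $A^\times$ to that of $\GL_N(F)$, and $z'$ is the pullback of $z$ (cf.\ \cite{co}). Expanding an irreducible $\pi$ in standard modules, we see that
\begin{equation}\label{zz}
z'(\pi')=z(\pi)\quad\text{if $\pi,\pi'$ are irreducible and }\LJ(\pi)=\pm\pi'.
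\end{equation}

\section{Symmetric pairs}\label{pairs}

\subsection{Orbits}\label{orbits}
Up to and including Lemma \ref{regular}, $F$ may be any field. Write $A=\End_D(V)$, where $D$ is a division algebra of index $\ell$. Then $V$ is an $E\otimes D^\op$-module, free over $E$ and of dimension $2n\ell$ over $F$. These properties determine it up to isomorphism. In inductions we fix $E$ and $D$ and indicate $n$ by a subscript. If no such $V$ exists, the primed spaces are taken to be empty.

Write $A=\fh'\oplus\fs'$ and $g=g_++g_-$ for the decomposition into $E$-linear and conjugate-linear parts. Put $S'=H'\backslash G'$. We identify $S'$ with the conjugacy class of a generator $\theta$ of $E$ by $g\mapsto g^{-1}\theta g$. The group $H'$ acts on $\fs'$ and $S'$ by conjugation. The same definitions for $F\times F\subset\M_{2n}(F)$ give $\fh$, $\fs$ and $S$. Coinvariants and orbital integrals are twisted by $\eta$ on unprimed spaces and untwisted on primed spaces. On $\fs$ we put $\kappa\mat0bc0=\eta(\det c)$.

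For $X\in\fs'$ put $t(X)=X^2$, and for $g\in S'$ put $t(g)=(g^{-1})_-g_-$. The map $X\mapsto H'(1+X)$ is an equivariant isomorphism
\begin{equation}\label{chart}
\{X\in\fs':1+X\in G'\}\xrightarrow{\ \sim\ }\{g\in S':g_+\in G'\},\qquad t(1+X)=\frac{X^2}{X^2-1}.
\end{equation}
Its unprimed version preserves $\kappa$.

For $y$ in $\fs'$ or $S'$, the element $t(y)$ commutes with $E$ and with $y$. Its reduced characteristic polynomial $P_y$ in the $E$-algebra $\fh'$ has coefficients in $F$. Both facts can be checked in the split case. For $\fs$ they are clear, since $bc$ and $cb$ have the same characteristic polynomial. For $S$, let $e=\mat1000$. Then $t(g)=(e-g^{-1}eg)^2$, which commutes with both idempotents. By \eqref{chart} and Zariski density,
\begin{equation}\label{four}
\begin{gathered}
\text{$t(g)$ has the same characteristic polynomial}\\
\text{on each eigenspace of $e$ and of $g^{-1}eg$.}
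\end{gathered}
\end{equation}
In the same way, $P_X(1)=\Nrd(1+X)$ and
\begin{equation}\label{values}
P_g(1)=\Nrd(g_+)/\Nrd(g),\qquad P_g(0)=\pm\Nrd(g_-)/\Nrd(g).
\end{equation}

Let $\CP$ be the space of monic polynomials of degree $n$. We call $P\in\CP$ \emph{regular} if it is separable and $P(0)\neq0$; for $S$ and $S'$ we also require $P(1)\ne0$. The elements with regular invariant are the usual regular semisimple ones \cite{jr,guo}. For regular $P$ put $L=F[T]/(P)$. Let $x\in L^\times$ be $T$ in the case of $\fs'$, and $T/(T-1)$ in the case of $S'$.

\begin{lem}\label{regular}
A regular $P$ occurs in $\fs'$ (or $S'$) if and only if $A\otimes L$ and the quaternion algebra $(E\otimes L,x)$ have the same class in $\Br(L)$. The fiber over $P$ is then a single orbit, with stabilizer $L^\times$.
\end{lem}

\begin{proof}
By \eqref{chart} and \eqref{values} it suffices to treat $\fs'$. For any $P\in\CP$ with $P(0)\ne0$, put $R_P=F[T]/(P)$ and
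$$\CA_P=\big((E\otimes R_P)\oplus(E\otimes R_P)\xi\big)\otimes_F D^\op,\qquad \xi^2=T,\quad \xi a=\bar a\xi\ \ (a\in E).$$
This is an Azumaya algebra of degree $2\ell$ over $R_P$. Its modules are free over $E$, since $\xi$ is invertible. Letting $\xi$ act by $X$ therefore identifies the orbits with invariant $P$ with the isomorphism classes of $\CA_P$-modules on which $T$ has characteristic polynomial $P^{2\ell}$. For separable $P$, these are the modules which are free of rank $2\ell$ over $L$. Such a module exists exactly when $\CA_P$ is split. It is then unique, with automorphism group $L^\times$.
\end{proof}

Let $F$ be local again, and put $\epsilon=\exp(2\pi i\,\inv D)$. By local class field theory, the condition of the lemma reads
\begin{equation}\label{criterion}
\eta(\N_{L_1/F}\,x)=\epsilon^{[L_1:F]}\quad\text{for every direct factor $L_1$ of $L$}.
\end{equation}
For $Y$ any of $\fs,S,\fs',S'$ and $f\in\CC(Y)$, we define $O(P,f)$ as in the introduction, by integrating over $L^\times\backslash H$ or $L^\times\backslash H'$. Integration over $H$ on the left identifies $\oC(G)$ with $\oC(S)$ and preserves orbital integrals. The same holds for $G'$.

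\subsection{Descendants}
For $U\subset\CP$, let $Y_U$ be the set of $y\in Y$ with $P_y\in U$. We use the same notation for a central simple algebra of degree $n$, with the reduced characteristic polynomial and the conjugation action of the unit group.

\begin{lem}\label{split}
Let $P_0=P_1P_2$ with $P_1,P_2$ monic and coprime, of degrees $n_1,n_2$. Multiplication identifies a product $U_1\times U_2$ of small neighborhoods of $P_1,P_2$ with a neighborhood $U$ of $P_0$. For each of the four spaces $Y$ there is an isomorphism
$$\oC(Y_{n,U})\simeq\oC(Y_{n_1,U_1})\otimes\oC(Y_{n_2,U_2})$$
which preserves orbital integrals.
\end{lem}

\begin{proof}
The first assertion follows from the inverse function theorem, the Jacobian being the resultant. If $P_y=Q_1Q_2$ with $Q_i\in U_i$, then $V=V_1\oplus V_2$ with $V_i=\ker Q_i(t(y))$. This decomposition depends continuously on $y$ and is stable under $E$, $D$ and $y$. Each $V_i$ is free over $E$, since $P_y\in F[T]$. In the case of $S'$ it is also free over $g^{-1}Eg$, by \eqref{four}. Thus $y|_{V_i}$ belongs to a copy of $Y_{n_i,U_i}$. Decompositions of this type form a homogeneous space $H'/(H'_{n_1}\times H'_{n_2})$, and Frobenius descent applies. The unprimed case is the same, since $\eta$ and $\kappa$ are multiplicative in direct sums.
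\end{proof}

\begin{lem}\label{morita}
Let $P_0$ be a power of an irreducible polynomial $Q\ne T$, possibly inseparable. For a small neighborhood $U$ of $P_0$, we have $\oC(\fs_U)\simeq\oC(\M_n(F)_U)$. Either $\fs'_U$ is empty, or $\oC(\fs'_U)\simeq\oC(\fc_U)$ for a central simple $F$-algebra $\fc$ of degree $n$ such that $\fs'_U$ and $\fc_U$ have the same image in $U$. These isomorphisms preserve orbital integrals.
\end{lem}

\begin{proof}
For $\fs$, apply Frobenius descent to the map $\mat0bc0\mapsto c\in\GL_n(F)$.

For $\fs'$, put $F_0=F[T]/(Q)$. The map $\Br(F)\to\Br(F_0)$ multiplies invariants by $[F_0:F]$, so it is onto. Choose a central division algebra $C$ over $F$, of index $m$, such that $C^\op\otimes F_0$ has the class of $\CA_{P_0}\otimes_{R_{P_0}}F_0$. Consider the $R_P$-algebra isomorphisms
$$\iota_P:\M_m(\CA_P)\xrightarrow{\ \sim\ }\M_{2\ell}(C^\op)\otimes R_P .$$
They are the sections of a $\mathrm{PGL}_{2\ell m}$-torsor over the universal $\mathrm{Spec}\,R_P$, which is finite and flat over the variety of $P$ with $P(0)\ne0$. By Weil restriction they form a smooth scheme over that variety. At $P_0$ an isomorphism exists over $F_0$, and it lifts to $R_{P_0}$ by smoothness. By the implicit function theorem, we can choose $\iota_P$ continuously for $P$ in a neighborhood $U$.

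Put $N=2n\ell m$. Let $Z$ be the space of pairs $(P,\rho)$, where $P\in U$ and $\rho$ is a representation of $\M_m(\CA_P)$ on $F^N$ in which $T$ has characteristic polynomial $P^{2\ell m}$. Assume that $\fs'_U$, and hence $Z$, is nonempty. Restriction of $\rho$ to $\M_m(E\otimes D^\op)$ maps $Z$ to the single $\GL_N(F)$-orbit of representations isomorphic to $V^m$. The stabilizer is $H'$ and the fiber is $\fs'_U$. Restriction of $\rho\circ\iota_P^{-1}$ to $\M_{2\ell}(C^\op)$ maps $Z$ to the orbit of $W^{2\ell}$, where $W$ is a $C^\op$-module of dimension $nm$ over $F$. Put $\fc=\End_C(W)$. Now the stabilizer is $\fc^\times$ and the fiber is $\fc_U$. Apply Frobenius descent to both maps. At regular points all stabilizers are identified with $R_P^\times$, so the measures agree.
\end{proof}

\begin{cor}\label{constancy}
Orbital integrals, and the property of coming from the primed side, are locally constant on the set of regular polynomials. If a regular $P_0$ comes from $G'$ and $U$ is a small compact open neighborhood of $P_0$, there are $f\in\CC(G)$ and $f'\in\CC(G')$, supported over $U$, with $O(\cdot,f)=O(\cdot,f')=\mathbf 1_U$.
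\end{cor}

\begin{proof}
The chart \eqref{chart} and the two lemmas reduce the first assertion to the standard one for conjugacy classes near a regular elliptic element. For the second, take on each side a function with nonzero orbital integral at $P_0$, multiply it by $\mathbf 1_U(P_g)$, and rescale.
\end{proof}

\subsection{The null-cone}
This subsection applies to both $\fs$ and $\fs'$, and we drop the primes. Let $\CN\subset\fs$ be the fiber over $T^n$. For $a\in F^\times$ put $D_af(X)=|a|^{-n^2}f(X/a)$.

\begin{lem}\label{weights}
The space $\oC(\CN)$ is finite dimensional, and $D_\varpi$ has no eigenvalue of absolute value $1$ on it.
\end{lem}

\begin{proof}
Let $X\in\CN$. By descending induction, choose submodules $W_i\subset V$ with $\ker X^i=\ker X^{i-1}\oplus W_i$ and $XW_{i+1}\subset W_i$. Their isomorphism classes determine the orbit of $X$, so there are finitely many orbits. Let $d(a)\in H$ act on $W_i$ by $a^{-i}$. Then $d(a)Xd(a)^{-1}=aX$, so each orbit is stable under dilations. Since coinvariants are right exact, it suffices to treat one orbit.

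Its coinvariants are either zero or dual to the line spanned by
$$\mu(f)=\int_{H/H_X}f(hXh^{-1})\eta(h)\,dh.$$
The stabilizer $H_X$ is the unit group of the centralizer $\fh_X$. Substituting $hd(a)$ for $h$ gives $\mu(D_af)=\pm|a|^{w-n^2}\mu(f)$, where $w$ is the sum of the weights of $d$ on $\fh_X$. We show that $w<n^2$ (cf.\ \cite[Lemma 3.1]{jr}).

After extending scalars we may assume that the pair is split. Let $p_i,q_i$ be the dimensions of the two graded parts of $W_i$, and put $\delta_i=p_i-q_i$. Let $\fp\subset\fh$ be the stabilizer of the flag $(\ker X^i)$, and $\fn\subset\fs$ the space of maps which lower it by at least one step. The centralizer of $X$ in $\M_{2n}$ preserves the flag and has dimension $\sum(\dim W_i)^2$. Hence $\mathrm{ad}X$ maps the parabolic subalgebra of the flag onto its nilradical. Taking graded parts, $\mathrm{ad}X:\fp\to\fn$ is onto, with kernel $\fh_X$. It raises weights by $1$. Since $\sum\delta_i=0$, we get
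$$w=\dim\fn+\sum_{i<j}(j-i)\delta_i\delta_j=n^2-\sum_ip_iq_i-\sum_i(\delta_1+\dots+\delta_i)^2 .$$
This is less than $n^2$ because $p_1q_1+\delta_1^2>0$.
\end{proof}

Define $\nu$ by $P_X=T^n-\nu(X)T^{n-1}+\cdots$. It is a quadratic form on $\fs$ with polar form $\Trd(XY)$, which is nondegenerate in every characteristic. Let $m_a$ denote multiplication by $\psi(a\nu)$, and $\CF$ the Fourier transform. The use of the Weil representation in the next proof follows \cite{jr,ag,bp}.

\begin{prop}\label{rigid}
Let $\mathcal W_1\subset\mathcal W_2\subset\CC(\fs)$ be subspaces which contain the trivial functions and are stable under $\CF$ and all $m_a$. If every element of $\mathcal W_2$ vanishing on $\CN$ lies in $\mathcal W_1$, then $\mathcal W_1=\mathcal W_2$.
\end{prop}

\begin{proof}
By Weil's theorem \cite{we}, which includes characteristic $2$, the Fourier transform of $\psi(a\nu)$ is $\gamma_a|a|^{-n^2}\psi(-\nu/a)$ with $|\gamma_a|=1$. Writing out the convolution with this function gives
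$$\CF m_a\CF^{-1}=\gamma_a\,m_{-1/a}\,D_a\,\CF\,m_{-1/a}.$$
So $D_a$ preserves both spaces. Since $m_af-f$ vanishes on $\CN$, each $m_a$ acts trivially on $\mathcal W_2/\mathcal W_1$. On this quotient we therefore have $D_\varpi=\gamma_\varpi^{-1}\CF^{-1}$, and $D_\varpi^4=\gamma_\varpi^{-4}$.

On the other hand, an element of the kernel of $\mathcal W_2\to\oC(\CN)$ vanishes on $\CN$ after subtraction of a trivial function, so it lies in $\mathcal W_1$. Thus $\mathcal W_2/\mathcal W_1$ is a subquotient of $\oC(\CN)$. It is zero by Lemma \ref{weights}.
\end{proof}

\section{Smooth transfer}\label{transfer}

\subsection{Definitions}
Let $(Y,Y')$ be $(S,S')$ or $(\fs,\fs')$. Define $f\lr f'$ and $\CC(Y)_0$ as for the groups. Call a function \emph{null} if its regular orbital integrals vanish. Let $\CI(Y')$ and $\CI(Y)_0$ be the spaces of functions $O(\cdot,f)$ with $f$ in $\CC(Y')$ and in $\CC(Y)_0$. Theorem \ref{main1} is the case $(S,S')$ of the following statement.

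\begin{thm}\label{both}
We have $\CI(Y')=\CI(Y)_0$, and null functions on $Y$ or $Y'$ are trivial.
\end{thm}

\begin{thm}\label{fourier}
\begin{enumerate}
\item If $f\in\CC(\fs)$, $f'\in\CC(\fs')$ and $f\lr f'$, then $\wh f\lr c\wh{f'}$ for some $c\neq0$.
\item The space $\CC(\fs)_0$ is stable under the Fourier transform.
\end{enumerate}
\end{thm}

Taking $f=0$ or $f'=0$ in the first part shows that null functions are stable under the Fourier transform. On $\fs_n$ this holds for every $n$, since we may take $A=\M_{2n}(F)$.

\begin{prop}\label{implies}
Theorem \ref{fourier} implies Theorem \ref{both}.
\end{prop}

\subsection{Fundamental lemma}\label{FL}
Let $E/F$ be an unramified field extension and $A=\End_F(E^n)$. Identify $G'$ with $G$ by an $\CO$-basis of $\CO_E^n$, and give the maximal compact subgroups of $H$ and $H'$ volume $1$. For $m\ge0$, let $\phi_m$ be the characteristic function of $\{g\in\M_{2n}(\CO):v(\det g)=m\}$.

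\begin{lem}\label{fl}
We have $\phi_m\lr\phi_m$ for all $m\geq0$.
\end{lem}

\begin{proof}
Like Guo \cite{guo}, who treats $m=0$, we reduce to the base change fundamental lemma. It says the following. For a spherical function $\varphi$ on $\GL_n(E)$, the orbital integral of $\mathrm{bc}(\varphi)$ at a regular semisimple $x\in\GL_n(F)$ equals the twisted orbital integral of $\varphi$ at $\delta$ if $x$ is conjugate to $\delta\bar\delta$, and is $0$ if there is no such $\delta$. See \cite[Chapter 1, Theorem 4.5]{ac}, and \cite{hl1} in positive characteristic.

Let $\tau_i$ and $\tau_i'$ be the analogues of $\phi_i$ on $\GL_n(F)$ and $\GL_n(E)$, taken to be zero unless $i$ is an integer $\geq 0$. Put $\beta_i=\sum_{a+b=i}(-1)^b\tau_a*\tau_b$. Tamagawa's formula for the Satake transforms is
\begin{equation}\label{tamagawa}
\sum_i\mathrm{Sat}(\tau_i)u^i=\prod_{r=1}^n\big(1-q^{(n-1)/2}z_ru\big)^{-1}.
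\end{equation}
It shows that $\beta_i=\mathrm{bc}(\tau'_{i/2})$.

Represent a regular $P$ by $\gamma=\mat1x11$, so that $\kappa(\gamma)=1$. Put $i=m-v(\det(1-x))$ and $j=i+v(\det x)$. Write $h_1\CO^{2n}=\Lambda_+\oplus\Lambda_-$ and $h_2\CO^{2n}=M_+\oplus M_-$. Then $h_1^{-1}\gamma h_2$ is integral exactly when
$$M_+\subset\Lambda_+\supset xM_-\subset x\Lambda_-\supset xM_+ .$$
Let $i_1,\dots,i_4$ be the lengths of these four inclusions. The condition on the determinant is $i_1+i_3=i$, and it forces $i_2+i_4=j$. Also $\eta(h_2)=(-1)^{i_3+i_4}$. Sum over $\Lambda_\pm$ and $M_-$ with $M_+$ fixed. Since the spherical algebra is commutative, we find that $O(P,\phi_m)$ on $G$ is the orbital integral at $x$ of $\beta_i^\vee*\beta_j$. Here $\varphi^\vee(g)=\varphi(g^{-1})$.

The polynomial $P$ comes from $G'$ exactly when $x$ is conjugate to some $\delta\bar\delta$. It is then represented by $\gamma'=1+\delta\sigma$, where $\sigma$ is conjugation on $E^n$, and $\det\gamma'=\det(1-x)$. As $E/F$ is unramified, $\CO_E$-lattices $M,\Lambda$ satisfy $\gamma'M\subset\Lambda$ exactly when $M\subset\Lambda\supset\delta\bar M$. The $\CO_E$-lengths of these inclusions must be $i/2$ and $j/2$. So $O(P,\phi_m)$ on $G'$ is the twisted orbital integral at $\delta$ of $(\tau'_{i/2})^\vee*\tau'_{j/2}$. The base change of this function is $\beta_i^\vee*\beta_j$.
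\end{proof}

\subsection{Proof of Proposition \ref{implies}}
We need the known analogue of Theorem \ref{both} for ordinary orbital integrals.

\begin{thm}\label{inner}
Let $\fc$ be a central simple $F$-algebra of degree $n$. Null functions on $\fc^\times$ are trivial. The regular orbital integrals on $\fc^\times$, extended by zero, are exactly those on $\GL_n(F)$ which vanish at the classes not coming from $\fc^\times$.
\end{thm}

\begin{proof}
In characteristic $0$ see \cite{dkv}. In positive characteristic, characters are locally integrable \cite{le1,ba2,le2}, and the trace Paley--Wiener theorem and the density of characters hold \cite{hl2}. By the Weyl integration formula a null function has vanishing traces, so it is trivial. The transfer from $\fc^\times$ to $\GL_n(F)$ is proved in \cite{ba2}.

For the converse, let $f$ satisfy the vanishing condition. By the Weyl integration formula, $\pi\mapsto\mathrm{tr}\,\pi(f)$ factors through $\LJ$. By the properties of $\LJ$ in \S\ref{notations}, the resulting linear form is regular in induced families and is supported on finitely many components. So it is the trace form of a function $f'$ on $\fc^\times$. Up to the fixed sign, a transfer of $f'$ has the same traces as $f$, and hence the same orbital integrals.
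\end{proof}

\begin{proof}[Proof of Proposition \ref{implies}]
We use induction on $n$. All spaces in Theorem \ref{both} are modules over the locally constant functions on $\CP$. So it suffices to prove the theorem near each $P_0\in\CP$, that is, for functions supported over a small compact open neighborhood of $P_0$.

Suppose that $P_0$ has two distinct irreducible factors, and apply Lemma \ref{split}. By \eqref{criterion}, $Q_1Q_2$ comes from the primed side exactly when $Q_1$ and $Q_2$ both do. So both $\CI(Y')$ and $\CI(Y)_0$ are locally the tensor products of the corresponding spaces of ranks $n_1$ and $n_2$. The induction hypothesis gives the theorem near $P_0$. For $(\fs,\fs')$, Lemma \ref{morita} and Theorem \ref{inner} give it near every remaining $P_0\ne T^n$.

The theorem for $(\fs,\fs')$ thus holds for functions vanishing on the null-cone. We now apply Proposition \ref{rigid} to the following inclusions:
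\begin{itemize}
\item trivial functions inside null functions, on $\fs$ and on $\fs'$;
\item functions which have a transfer, inside $\CC(\fs')$;
\item functions which have a transfer, inside $\CC(\fs)_0$.
\end{itemize}
These spaces are stable under $m_a$ because $\nu$ is a coefficient of $P_X$. They are stable under $\CF$ by Theorem \ref{fourier} and the equivariance of $\CF$. So each inclusion is an equality, and the case $(\fs,\fs')$ is proved.

For $(S,S')$, the chart \eqref{chart} now gives the theorem near every $P_0$ with $P_0(1)\ne0$. Only $(T-1)^n$ is left. The space $\fs'$ contains an invertible element $j$, because $V$ is isomorphic to its conjugate. The map $g\mapsto jg$ is an equivariant automorphism of $S'$, and $t(jg)=1-t(g)$. It replaces $x$ by $x^{-1}$, so it preserves \eqref{criterion}. On $S$ take $j=\mat0110$. Then $\kappa(jg)=\eta(\N_{L/F}x)\kappa(g)$, and this factor is the constant $\epsilon^n$ on the orbits coming from $S'$. Hence the theorem near $(T-1)^n$ follows from the theorem near $T^n$.
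\end{proof}

\section{Local calculations}\label{local}
In the first two subsections we assume Theorem \ref{main2} and prove Theorem \ref{fourier}. The third is unconditional.

\subsection{Fourier transforms and $\gamma$-factors}
For an irreducible representation $\pi$ of $A^\times$ and $\Phi\in\CC(A)$, the functional equation of \cite{gj} is
\begin{equation}\label{GJ}
\int\wh\Phi(g)\pi(g^{-1})|\Nrd\, g|^{n+\frac12-s}dg=\pm\gamma(s,\pi,\psi)\int\Phi(g)\pi(g)|\Nrd\, g|^{n-\frac12+s}dg ,
\end{equation}
with a sign depending only on $A$. The $\gamma$-factor is multiplicative in the cuspidal support. It is preserved by the Jacquet--Langlands correspondence in every characteristic \cite[Theorem 2.2(g)]{abps}.

Let $\chi$ be a character of $F^\times$, viewed on $G$ and $G'$ through the reduced norm. Expand $\gamma(s,\pi\otimes\chi,\psi)=\sum_mz_m(\pi)q^{-ms}$ as a Laurent series at $q^{-s}=0$. On a Bernstein component, the left side is a product $\prod R_i(u_iq^{-s})$, where the $R_i$ are fixed rational functions and the $u_i$ are the twisting parameters. So each $z_m$ is a Laurent polynomial in the $u_i$, and $z_m\in\fZ(G)$. The corresponding coefficient for $G'$ is $z_m'$.

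\begin{proof}[Proof of Theorem \ref{fourier}(1)]
If $f\lr f'$, then $f(a\,\cdot)\lr\eta(a)^nf'(a\,\cdot)$. So we may assume that $f$ and $f'$ are supported on topologically nilpotent elements. For a large integer $r$, put $\lambda=\varpi^{-2r}$ and choose $\chi$ with $\chi(1+a)=\psi(\lambda a)$ for $a\in\varpi^r\CO$. We describe a construction on $G$. The same construction is made on $G'$, with the same $r$ and $\chi$.

Before choosing $r$, fix an order $\fb\subset\fh$, with dual lattice $\fb^*$, and a compact open subgroup $J\subset H$ such that $f$ and $\wh f$ are invariant under left and right multiplication by $J$. Take $r$ so large that $J$ contains $1+\varpi^r\fb$, $1+\varpi^r\fb^*$, and $1-X^2$ for all $X\in\lambda^{-1}\Supp\wh f$.

Put $\alpha=\chi^{-1}\mathbf 1_J\in\CC(\fh)$. For $b\in\varpi^r\fb$ we have $\Nrd(1+b)\equiv1+\Trd\, b$ modulo $\varpi^{2r}$, so $\chi(1+b)=\psi(\lambda\,\Trd\, b)$. In
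$$\wh\alpha(Y)=\int_J\chi(u)^{-1}\psi(\Trd\,uY)\,du,$$
replace $u$ by $(1+b)u$ and average over $b\in\varpi^r\fb$. Only those $u$ with $uY\in\lambda(1+\varpi^r\fb^*)$ contribute. Hence $\wh\alpha$ is supported on $\lambda J$. A change of variable gives $\wh\alpha(\lambda u)=\wh\alpha(\lambda)\chi(u)$ for $u\in J$, and $\wh\alpha(\lambda)\neq0$ by Fourier inversion.

Let $\Phi=\alpha\otimes f$ on $\fh\oplus\fs$, so that $\wh\Phi=\wh\alpha\otimes\wh f$. Both functions have compact support in $G$, and $|\Nrd|$ is constant on these supports, equal to $1$ and to $q^{4nr}$. Put $\varphi=\chi\Phi$ and $\varphi^\sharp(g)=\chi(g)\wh\Phi(g^{-1})$. Apply \eqref{GJ} to $\pi\otimes\chi$ and compare the coefficients of $q^{-4nrs}$. Since irreducible representations separate test functions, we obtain
\begin{equation}\label{sharp}
\varphi^\sharp=c_1\,z_{4nr}*\varphi,\qquad c_1\ne0 .
\end{equation}

Both functions are supported on elements $h(1+X)$ with $h\in H$ and $X\in\fs$. Using $(1+X)^{-1}=(1-X)(1-X^2)^{-1}$, we compute
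\begin{align*}
\varphi\big(h(1+X)\big)&=\mathbf 1_J(h)\,\chi(P_X(1))\,f(X),\\
\varphi^\sharp\big(h(1+X)\big)&=c_2\,\mathbf 1_J(\lambda h)\,\chi(P_X(1))^{-1}\,\wh f(-\lambda X),
\end{align*}
where $c_2\ne0$. Integrate over $h$ and use \eqref{chart}. The factor $\chi(P_X(1))$ depends only on the invariant. So the first formula shows that $\varphi$ is a transfer of a nonzero multiple of $\varphi'$. By \eqref{sharp} and Theorem \ref{main2}, the same holds for $\varphi^\sharp$ and $\varphi'^\sharp$. By the second formula it holds for $\wh f(-\lambda\,\cdot)$ and $\wh{f'}(-\lambda\,\cdot)$; note that these functions vanish where $P_X(1)=0$. Undoing the dilation finishes the proof.
\end{proof}

\subsection{Parabolic descent}
The following argument adapts \cite[\S\S6.1 and 8.1]{zh1} to an arbitrary algebra $A$.

\begin{proof}[Proof of Theorem \ref{fourier}(2)]
Let $n=n_1+n_2$ with $n_1\ge1$ and $n_2\geq0$, and write $F^{2n}=V_1\oplus V_2$ accordingly. Put $\fr=\fs_{n_1}\oplus\fs_{n_2}$. Let $\mathfrak u\subset\fh$ and $\fn\subset\fs$ consist of the maps from $V_2$ to $V_1$. Define
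$$f^\fr(X)=\int_{H(\CO)}\int_\fn f\big(k^{-1}(X+Z)k\big)\eta(k)\,dZ\,dk,\qquad X\in\fr .$$
Since $\fn^\perp=\fr\oplus\fn$, the map $f\mapsto f^\fr$ commutes with the Fourier transform, up to a positive constant.

Let $X\in\fr$ be regular in $\fs$, with invariants $(P_1,P_2)$. Conjugation by $1+u$, for $u\in\mathfrak u$, sends $X$ to $X+[X,u]$. The map $\mathrm{ad}X:\mathfrak u\to\fn$ is bijective, because $P_1$ and $P_2$ are coprime. Its Jacobian is constant on the orbit of $X$ under $H_{n_1}\times H_{n_2}$, since this group acts on $\mathfrak u$ and $\fn$ with the same determinant. The Iwasawa decomposition shows that $O(P_1P_2,f)$ is a nonzero multiple of $O((P_1,P_2),f^\fr)$.

Let $\tau$ be the involution of $\CC(\fr)$ which exchanges the two blocks of $\fs_{n_1}$. It commutes with the Fourier transform. It multiplies $O((P_1,P_2),\cdot)$ by $\eta(\N_{L_1/F}x)$, where $L_1=F[T]/(P_1)$. Coprime pairs are dense among the regular pairs. So, by \eqref{criterion} and Corollary \ref{constancy},
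$$f\in\CC(\fs)_0\iff(\tau-\epsilon^{n_1})f^\fr\text{ is null for every $n_1$}.$$
A null function on $\fr$ is a sum of tensors in which one factor is null. By the first part of the theorem, the condition on the right is stable under the Fourier transform.
\end{proof}

\subsection{A test function}
\begin{lem}\label{cusp}
Suppose that $\eta=1$. There is $\phi\in\CC(G)$ which is not null and satisfies $\int_N\phi(g_1ug_2)\,du=0$ for all $g_1,g_2\in G$ and all unipotent radicals $N$ of proper parabolic subgroups.
\end{lem}

\begin{proof}
We use an affine generic character, as in \cite{gr}. Order the basis of $F^n\oplus F^n$ so that its vectors lie alternately in the two summands. Let $\fP$ be the radical of the corresponding Iwahori order. The space $\fP/\fP^2$ has coordinates $x_1,\dots,x_{2n}\in\mathbb F_q$ given by the simple affine roots, and all the corresponding matrix entries belong to $\fs$. Fix a nontrivial character $\psi_0$ of $\mathbb F_q$. Let $\phi$ be the character $g\mapsto\psi_0(\sum x_i(g-1))$ of $1+\fP$, extended by zero.

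This character is nontrivial on the intersection of $1+\fP$ with any $N$. Indeed, conjugation by the Iwahori subgroup only rescales the $x_i$, so we may assume that $N$ is normalized by the diagonal torus. Then $N$ contains a simple affine root subgroup. This gives the vanishing of the integrals.

For $g\in1+\fP$, formula \eqref{values} shows that $v(P_g(0))=1$ exactly when all $x_i(g-1)$ are nonzero. The integral of $\phi$ over this set is $(-1)^{2n}\vol(1+\fP^2)\ne0$. Regular elements have full measure. So $\int\phi(g)\mathbf 1_U(P_g)\,dg\ne0$ for some compact open set $U$ of regular polynomials. Each fiber over $U$ is a single orbit. If $\phi$ were null, the localization principle \cite{be} would show that the integrand is trivial, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{global}
From the preceding three sections we use only \S\ref{orbits}, Corollary \ref{constancy} and Lemmas \ref{fl} and \ref{cusp}. Fix $f\lr f'$, an element $z\in\fZ(G)$ and a regular $P_0$. We must show that
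\begin{equation}\label{goal}
O(P_0,z*f)=O(P_0,z'*f').
\end{equation}

\paragraph{Fields and groups}
By weak approximation and Krasner's lemma, there is a global field $k$ with distinct places $w_1,\dots,w_{2n}$ such that $k_{w_i}\simeq F$. Fix three further finite places $u_0,u_1,u_2$, and let $\Sigma_0$ be the set of these $2n+3$ places. Choose a separable quadratic extension $k'/k$ which is $E$ at each $w_i$, is split at $u_0$ and at the archimedean places, and is a field at $u_1$ and $u_2$.

Let $\mathbf A$ be the central simple $k$-algebra of degree $2n$ with invariant $\inv A$ at each $w_i$, $1/2n$ at $u_1$, $-1/2n$ at $u_2$, and $0$ elsewhere. It is a division algebra. The field $k'$ embeds in it, because $2\,\inv\mathbf A_v$ at nonsplit places and $\inv\mathbf A_v$ at split places are killed by $n$. From now on $G,H,G',H',\eta$ denote the global objects, $Z$ is the center, and $\BA$ is the ring of adeles of $k$. Where $k'$ and $\mathbf A$ are both split, we identify the two pairs and their measures, so that each function is a transfer of itself.

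\paragraph{Orbits}
For $v\in\Sigma_0$ choose a regular polynomial $P_v$ as follows. At $w_i$ take $P_0$. At $u_0$ take one at which the function of Lemma \ref{cusp} has nonzero orbital integral. At $u_1$ and $u_2$ take any one which comes from $G'(k_v)$; it is irreducible. Let $(L_v,x_v)$ be the data attached to $P_v$.

Choose a separable extension $L/k$ of degree $n$ with $L\otimes k_v\simeq L_v$ for $v\in\Sigma_0$. Let $\xi\in\BA_L^\times$ have components $x_v$ over $\Sigma_0$ and $1$ elsewhere. In $\eta(\N_{L/k}\xi)$, the $2n$ places $w_i$ give equal signs and $u_0$ gives $1$. Each of $u_1,u_2$ gives $-1$, by \eqref{criterion}. So $\eta(\N_{L/k}\xi)=1$. By class field theory $\xi=x\cdot\N(\zeta)$, with $x\in L^\times$ and $\zeta$ an idele of $k'\otimes L$.

Multiply $x$ by the norm of an element of $(k'\otimes L)^\times$ close to $\zeta$ over $\Sigma_0$. Then $x$ is as close to $x_v$ as we wish for $v\in\Sigma_0$, and it is a local norm at all other places. Let $P^0\in k[T]$ be the characteristic polynomial of $x/(x-1)$. It is regular, and by Lemma \ref{regular} it comes from $G'(k_v)$ for every $v\notin\Sigma_0$. By Corollary \ref{constancy}, we may assume that $P^0$ has the properties required of $P_{u_0},P_{u_1},P_{u_2}$. We may also assume that replacing $P_0$ by the image of $P^0$ at any $w_i$ changes neither side of \eqref{goal}, nor the property of coming from the primed side.

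\paragraph{Places and functions}
Put $W=\{w_1\}$ if $P_0$ comes from $A^\times$, and $W=\{w_1,\dots,w_{2n}\}$ otherwise. In both cases $P^0$ comes from $G'(k_v)$ for all $v\notin W$.

Choose a finite set $\Sigma$ containing $\Sigma_0$ and the archimedean places, such that every $v\notin\Sigma$ is split or is as in \S\ref{FL}, and the unit $\phi_0$ has orbital integral $1$ at $P^0$. The last condition holds whenever $P^0$ is integral and its discriminant, $P^0(0)$ and $P^0(1)$ are units, by the computation in Lemma \ref{fl} with $i=j=0$. Choose $f_v\lr f'_v$ as follows:
\begin{itemize}
\item for $v\in W$, take $f$ and $f'$;
\item at $u_0$, take the function of Lemma \ref{cusp} on both sides;
\item at archimedean places, take on both sides the same smooth compactly supported function with nonzero orbital integral at $P^0$;
\item at the other places of $\Sigma$, take the functions of Corollary \ref{constancy} for a small neighborhood $U_v$ of $P^0$, with $U_{u_1}$ consisting of irreducible polynomials;
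\item outside $\Sigma$, take $\phi_0$.
\end{itemize}
Let $\mathbf f$ and $\mathbf f'$ be the products. Let $\mathbf f_z$ and $\mathbf f'_z$ be obtained from them by applying $z$ and $z'$ at every place of $W$. The invariants of the elements of their supports lie in a compact subset of $\BA^n$, which contains finitely many points of $k^n$. After shrinking $U_{u_1}$, we may assume that $P^0$ is the only such point.

\paragraph{The trace formulae}
Let $K_{\mathbf f}$ be the kernel of $\mathbf f$ on $L^2(G(k)Z(\BA)\backslash G(\BA))$. Put $[H]=H(k)Z(\BA)\backslash H(\BA)$ and
$$I(\mathbf f)=\int_{[H]\times[H]}K_{\mathbf f}(h_1,h_2)\,\eta(h_2)\,dh_1\,dh_2 .$$
Define $I'(\mathbf f')$ in the same way, without $\eta$. These are simple relative trace formulae of the kind used in \cite{fmw}. By the support condition at $u_1$, only finitely many rational double cosets contribute, and their invariants are regular and irreducible. Unfolding, and using the product formula for $\kappa$, we get
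\begin{equation}\label{geom}
I(\mathbf f)=\sum_Pa_P\prod_vO(P,f_v),\qquad I'(\mathbf f')=\sum_Pa_P\prod_vO(P,f'_v).
\end{equation}
Here $P$ runs over the regular irreducible polynomials over $k$, and $a_P$ is the finite positive volume of $\BA^\times L_P^\times\backslash\BA_{L_P}^\times$, with $L_P=k[T]/(P)$. In the second sum, a $P$ which does not come from $G'(k)$ contributes $0$, by Lemma \ref{regular} and the Hasse principle for $\Br(L_P)$.

By the choice at $u_0$, only representations which are supercuspidal at $u_0$ contribute, and the kernel $K_{\mathbf f}$ is cuspidal. So
$$I(\mathbf f)=\sum_\pi I_\pi(\mathbf f),\qquad I'(\mathbf f')=\sum_{\pi'}I'_{\pi'}(\mathbf f'),$$
with $\pi$ cuspidal. Over a number field these sums converge absolutely, by the rapid decay of the cuspidal kernel and of its spectral expansion. Over a function field they are finite: cusp forms of fixed level form a finite dimensional space of functions with compact support modulo the center, and $[H]$ maps properly to the automorphic quotient of $G$.

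We apply the global Jacquet--Langlands correspondence for the division algebra $\mathbf A$ (\cite{ba4} for number fields, \cite{br} for function fields). It attaches to each $\pi'$ a discrete representation $\pi$ of $G(\BA)$ with $\LJ(\pi_v)=\pm\pi'_v$ for all $v$. If $\pi'$ contributes, then $\pi$ is cuspidal, because $\pi_{u_0}$ is supercuspidal. Put
$$\Delta_\pi=I_\pi(\mathbf f)-\sum_{\pi'\mapsto\pi}I'_{\pi'}(\mathbf f').$$

\begin{lem}\label{separate}
We have $\Delta_\pi=0$ for every $\pi$.
\end{lem}

\begin{proof}
Only representations unramified outside $\Sigma$ occur. At finitely many $v\notin\Sigma$, replace the unit on both sides by a spherical function $\varphi_v$. We allow any $\varphi_v$ at split places, and linear combinations of the $\phi_m$ at inert places. By Lemma \ref{fl} and \eqref{geom},
\begin{equation}\label{relation}
\sum_\pi\Delta_\pi\prod_v\mathrm{tr}\,\pi_v(\varphi_v)=0 .
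\end{equation}
Fix $\pi_0$. We claim that \eqref{relation} remains true when the sum is restricted to a certain finite set $\{\pi_0,\dots,\pi_r\}$, independent of the $\varphi_v$. Over a function field the sum is already finite. Over a number field, apply the Stone--Weierstrass theorem on the product, over the split places outside $\Sigma$, of the compact spaces of unitary Satake parameters. This allows us to restrict the sum to those $\pi$ which agree with $\pi_0$ at these places. A cuspidal representation over $k'$ is determined by almost all of its components of degree one over $k$ \cite{ra}. Together with base change \cite{ac}, this shows that such a $\pi$ is $\pi_0$ or $\pi_0\otimes\eta$. The claim follows.

By strong multiplicity one, there are distinct places $v_1,\dots,v_r\notin\Sigma$ with $\pi_{i,v_i}\not\simeq\pi_{0,v_i}$. By \eqref{tamagawa} in rank $2n$, the traces of the $\phi_m$ separate unramified representations. So some combination $\varphi_{v_i}$ of $\phi_0$ and one $\phi_m$ has trace $0$ on $\pi_{i,v_i}$ and trace $1$ on $\pi_{0,v_i}$. With these choices the restricted sum is $\Delta_{\pi_0}$.
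\end{proof}

\paragraph{End of the proof}
By \eqref{zz} and Lemma \ref{separate},
$$I(\mathbf f_z)-I'(\mathbf f'_z)=\sum_\pi\Delta_\pi\prod_{w\in W}z(\pi_w)=0 .$$
Only $P^0$ contributes to the expansions \eqref{geom} for $\mathbf f_z$ and $\mathbf f'_z$. At each $v\notin W$ its two local orbital integrals are equal and nonzero. Cancelling them gives
$$O(P_0,z*f)^{|W|}=O(P_0,z'*f')^{|W|}.$$
If $P_0$ comes from $A^\times$, then $|W|=1$. If it does not, the right side is $0$. In both cases \eqref{goal} follows. This proves Theorem \ref{main2}, and with it Theorems \ref{fourier}, \ref{both} and \ref{main1}.\qed

\begin{proof}[Proof of Corollary \ref{maincor}]
We return to local notation. For (1), apply $e$ and $e'$ to a pair given by Theorem \ref{main1}. For (2), note that every spherical function has the form $z*\phi_0$, and use Lemma \ref{fl}.

For (3), we may assume that the central character is trivial, since otherwise both spaces are zero. The central element $\varpi$ acts trivially on $\oC(G)$. Only finitely many unramified twists of $\pi$ are trivial on $\varpi$. Choose $z\in\fZ(G)$, supported on the component of $\pi$, which is $1$ at $\pi$ and $0$ at the others among these twists. By Schur orthogonality, $z$ acts on $\CC(G/\varpi^{\mathbb Z})$ as the projector onto the summand belonging to $\pi$. So the relative characters of $\pi$ are the linear forms on the direct summand $z\oC(G)$. The representation $\pi'$ is also supercuspidal, and its relative characters are likewise the linear forms on $z'\oC(G')$. The map $\CT$ intertwines the two projectors and is injective. Passing to duals gives the assertion.
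\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ag} A.~Aizenbud and D.~Gourevitch, \emph{Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet--Rallis's theorem}, Duke Math. J. 149 (2009).
\bibitem{ac} J.~Arthur and L.~Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.
\bibitem{abps} A.-M.~Aubert, P.~Baum, R.~Plymen and M.~Solleveld, \emph{Depth and the local Langlands correspondence}, in Arbeitstagung Bonn 2013; arXiv:1311.1606.
\bibitem{ba1} A.~I.~Badulescu, \emph{Correspondance de Jacquet--Langlands pour les corps locaux de caract\'eristique non nulle}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).
\bibitem{ba2} A.~I.~Badulescu, \emph{Un r\'esultat de transfert et un r\'esultat d'int\'egrabilit\'e locale des caract\`eres en caract\'eristique non nulle}, J. Reine Angew. Math. 565 (2003).
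\bibitem{ba3} A.~I.~Badulescu, \emph{Jacquet--Langlands et unitarisabilit\'e}, J. Inst. Math. Jussieu 6 (2007).
\bibitem{ba4} A.~I.~Badulescu, \emph{Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations}, Invent. Math. 172 (2008).
\bibitem{br} A.~I.~Badulescu and Ph.~Roche, \emph{Global Jacquet--Langlands correspondence for division algebras in characteristic $p$}, IMRN (2017); arXiv:1302.5289.
\bibitem{be} J.~Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$}, Lecture Notes in Math. 1041, 1984.
\bibitem{bp} R.~Beuzart-Plessis, \emph{A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. 170 (2021).
\bibitem{co} J.~Cohen, \emph{Transfer of representations and orbital integrals for inner forms of $\GL_n$}, Canad. J. Math. 70 (2018).
\bibitem{dkv} P.~Deligne, D.~Kazhdan and M.-F.~Vign\'eras, \emph{Repr\'esentations des alg\`ebres centrales simples $p$-adiques}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
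\bibitem{fmw} B.~Feigon, K.~Martin and D.~Whitehouse, \emph{Periods and nonvanishing of central $L$-values for $\GL(2n)$}, Israel J. Math. 225 (2018).
\bibitem{gj} R.~Godement and H.~Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, 1972.
\bibitem{gr} B.~Gross and M.~Reeder, \emph{Arithmetic invariants of discrete Langlands parameters}, Duke Math. J. 154 (2010).
\bibitem{guo} J.~Guo, \emph{On a generalization of a result of Waldspurger}, Canad. J. Math. 48 (1996).
\bibitem{hai} T.~Haines, \emph{The stable Bernstein center and test functions for Shimura varieties}, London Math. Soc. Lecture Note Ser. 415, 2014.
\bibitem{hal} T.~Hales, \emph{On the fundamental lemma for standard endoscopy: reduction to unit elements}, Canad. J. Math. 47 (1995).
\bibitem{hl1} G.~Henniart and B.~Lemaire, \emph{Changement de base et induction automorphe pour $\GL_n$ en caract\'eristique non nulle}, M\'em. Soc. Math. Fr. 124 (2011).
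\bibitem{hl2} G.~Henniart and B.~Lemaire, \emph{Repr\'esentations des espaces tordus sur un groupe r\'eductif connexe $p$-adique}, Ast\'erisque 386 (2017).
\bibitem{jr} H.~Jacquet and S.~Rallis, \emph{Uniqueness of linear periods}, Compositio Math. 102 (1996).
\bibitem{le1} B.~Lemaire, \emph{Int\'egrabilit\'e locale des caract\`eres-distributions de $\GL_N(F)$ o\`u $F$ est un corps local non-archim\'edien de caract\'eristique quelconque}, Compositio Math. 100 (1996).
\bibitem{le2} B.~Lemaire, \emph{Int\'egrabilit\'e locale des caract\`eres tordus de $\GL_n(D)$}, J. Reine Angew. Math. 566 (2004).
\bibitem{lm} Q.~Li and A.~Mihatsch, \emph{Arithmetic transfer for inner forms of $\GL_{2n}$}, arXiv:2307.11716.
\bibitem{mw} Z.~Mao and C.~Wan, \emph{The unit and spherical Hecke fundamental lemmas for the Friedberg--Jacquet comparison}, arXiv:2611.39863.
\bibitem{ra} D.~Ramakrishnan, \emph{A mild Tchebotarev theorem for $\GL(n)$}, J. Number Theory 146 (2015).
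\bibitem{wa} J.-L.~Waldspurger, \emph{Le lemme fondamental implique le transfert}, Compositio Math. 105 (1997).
\bibitem{we} A.~Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. 111 (1964).
\bibitem{xue1} H.~Xue, \emph{Epsilon dichotomy for linear models}, Algebra Number Theory 15 (2021).
\bibitem{xue2} H.~Xue, \emph{Orbital integrals on $\GL_n\times\GL_n\backslash\GL_{2n}$}, Canad. J. Math. 74 (2022).
\bibitem{xz} H.~Xue and W.~Zhang, \emph{Twisted linear periods and a new relative trace formula}, Peking Math. J. 8 (2025).
\bibitem{zh1} C.~Zhang, \emph{On the smooth transfer for Guo--Jacquet relative trace formulae}, Compositio Math. 151 (2015); arXiv:1302.1639.
\bibitem{zh2} C.~Zhang, \emph{On linear periods}, Math. Z. 279 (2015).
\bibitem{wz} W.~Zhang, \emph{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. 180 (2014).
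\end{thebibliography}

\end{document}
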